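\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pf}{\noindent$\Box$\ }
\newcommand{\qed}{\hfill\rule{.2cm}{.2cm}\par\medskip}

\begin{document}

\begin{center}
{\large\bf Localization for polymers with long jumps:\\
The Poisson--Dirichlet law of the corridors.}
\end{center}
\begin{center}
Claude\\
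Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider directed polymers in random environment on $\Z^d$ whose jump
probabilities decay like $|x|^{-d-\alpha}$, in an environment with a regular
density. We determine how the mass of the polymer is distributed in the
localized phase. At a typical time, the polymer measure splits into infinitely
many corridors of bounded width, far from one another, and their masses
converge in law to the Poisson--Dirichlet distribution with parameter
$d/(d+\alpha)$. This holds for all $d\geq1$, all $\alpha>0$ and all temperatures
in the localized phase. In particular, the mean fraction of time that two
replicas spend at bounded distance jumps from $0$ to $\alpha/(d+\alpha)$ at the
transition.
\end{abstract}

{\footnotesize\noindent{\bf Short Title.} Poisson--Dirichlet Corridors}

\section{Introduction}

A directed polymer is a random walk whose law is reweighted by a random
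potential, independent in time and space. It has two phases, according to
whether the quenched free energy equals the annealed one or is smaller. In the
second case the law of the endpoint has macroscopic atoms \cite{CH,CSY}, and
the polymer is called localized. Comets \cite{Co} carried this classification
over to walks with long jumps, and studied how the jump tails and the dimension
affect it. The existence of the phases is now well understood for such walks
\cite{Wei,JL}. In particular, Junk and Lacoin \cite{JL} proved that the two
critical points considered in \cite{Co} coincide.

The geometry of the localized phase is less well understood. The informal
picture, recalled in \cite{Co}, is that the polymer follows a few favorable
corridors. One would like to know how many there are, and what mass each one
carries. Bates and Chatterjee \cite{BC1} proved that the endpoint law is
asymptotically purely atomic, and Bates \cite{Ba1} extended this to arbitrary
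walks. Their limit objects may have several distant pieces, and the number of
pieces is left undetermined. The results on path localization in Gaussian
environment \cite{BC2,Ba2} do not identify the masses either. A single favorite
region is found for the stationary log-gamma polymer \cite{CN} and for the
continuum polymer \cite{DZ}. On a tree there are infinitely many, with
Poisson--Dirichlet masses of parameter $\beta_c/\beta$ \cite{DS,BRV}.
Poisson--Dirichlet laws also appear for polymers on the complete graph with
stable weights \cite{CMR}.

\medskip

The purpose of this paper is to answer the question for polymers on $\Z^d$ with
jump probabilities $|x|^{-d-\alpha+o(1)}$. Take a polymer of length $n$ in the
localized phase, and consider the quenched law of its position at a uniform
time in $\{1,\dots,n\}$. We prove that, as $n\to\infty$, this law breaks up into
clusters of bounded size at diverging distances, and that
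\begin{center}
\emph{the masses of the clusters are Poisson--Dirichlet with parameter}
$\displaystyle\ \theta=\frac d{d+\alpha}$.
\end{center}
The precise statement is Theorem \ref{th:main}. The parameter depends neither on
the temperature nor on the law of the environment. There is no restriction on
$\alpha>0$, so the picture of a single corridor fails even for walks with many
finite moments. To our knowledge, the statistics of the frozen phase on trees
had not been established for any polymer in a light-tailed i.i.d.\ environment
on $\Z^d$.

\medskip

The proof goes through the largest $m\leq1$, denoted by $m_c$, for which the
$m$-th moment of the partition function grows at the quenched rate. We first
show that the masses are Poisson--Dirichlet with parameter $m_c$, and then that
$m_c=\theta$. The inequality $m_c\geq\theta$ comes from the cost of jumping to a
rare favorable region. If it were strict, the jumps of the polymer would be too
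short to reach such regions as often as the Poisson--Dirichlet structure
requires.

Several tools are borrowed. The jump to a rare region is the rare stretch
strategy for copolymers \cite{BG}, where the exponent $1/(1+\alpha)$ already
appears. The identities of Section \ref{sec:local} are local versions of those
of Ghirlanda and Guerra \cite{GG}, whose link with Poisson--Dirichlet laws is
explained in \cite{Ta}. Comparing lengths $n$ and $n+\ell$ is a cavity argument,
in the spirit of \cite{ASS,BC1}. Fractional moments are used as in
\cite{CV,Co}.

\medskip

Section \ref{sec:model} recalls the Poisson--Dirichlet laws and defines the
model. Section \ref{sec:free} introduces $m_c$. In Section \ref{sec:local} we
look at independent replicas from a typical time, and find that they form
corridors by a seating rule with a random parameter. Sections \ref{sec:many} and
\ref{sec:slab} show that this parameter equals $m_c$, and Section
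\ref{sec:value} computes $m_c$. The last section gives the phase diagram and the
law of the corridors.

\section{Polymers with power-law jumps}\label{sec:model}

\subsection{Poisson--Dirichlet laws}

Let $\theta\in(0,1)$, and let $\xi_1>\xi_2>\dots$ be the points of a Poisson
process on $(0,\infty)$ with intensity $x^{-1-\theta}dx$. The law of the sequence
$w_l=\xi_l/\sum_i\xi_i$ is the Poisson--Dirichlet law ${\rm PD}(\theta)$.

Given $(w_l)$, attach independent labels with law $(w_l)$ to the integers
$1,2,\dots$, and let $\Pi_k$ be the partition of $\{1,\dots,k\}$ by equal labels.
These partitions obey the \emph{seating rule}:
\begin{equation}\label{eq:seat}
\mbox{given $\Pi_k$, the integer $k+1$ joins the block $B$ with probability }
\frac{|B|-\theta}k .
\end{equation}
This rule determines their law. A partition $\Pi$ of $\{1,\dots,k\}$ with blocks
$B_1,\dots,B_b$ has probability
\begin{equation}\label{eq:eppf}
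{\sf P}_\theta(\Pi)=\frac{\theta^{b-1}(b-1)!}{(k-1)!}
\prod_{i=1}^b\ \prod_{l=1}^{|B_i|-1}(l-\theta).
\end{equation}
The ranked block sizes of $\Pi_k$, divided by $k$, converge a.s.\ to $(w_l)$. See
\cite[Chapter 3]{Pi} and \cite{PY} for these facts.

\subsection{The model}

\noindent$\bullet$ {\it The random walk:} $(\{\w_n\}_{n\geq0},P)$ is a random walk
on $\Z^d$, $d\geq1$, started at $0$, with jump law $q$. We write $|\cdot|$ for the
supremum norm. We assume that, for some $\alpha\in(0,\infty)$,
\begin{equation}\label{eq:q}
q(x)=|x|^{-d-\alpha+o(1)}\quad\mbox{as }|x|\to\infty,
\qquad\mbox{and we set}\quad\theta=\frac d{d+\alpha}.
\end{equation}
Thus $\sum_xq(x)^m$ is finite for $m>\theta$ and infinite for $m<\theta$. No
symmetry is needed.

\medskip

\noindent$\bullet$ {\it The random environment:} the variables $\eta(t,x)$,
$t\geq1$, $x\in\Z^d$, are i.i.d.\ under $Q$, and centered without loss of
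generality. They have an absolutely continuous density $\varphi$ on $\R$ with
\begin{equation}\label{eq:env}
\int|\varphi'(y)|\,e^{b|y|}\,dy<\infty\qquad\mbox{for all }b>0.
\end{equation}
Then $\lambda(b)=\ln Q[e^{b\eta}]$ is finite for all $b\in\R$. With
$h=-\varphi'/\varphi$ on $\{\varphi>0\}$, we have
\begin{equation}\label{eq:ibp}
Q[h(\eta)F(\eta)]=Q[F'(\eta)]
\end{equation}
for all $C^1$ functions $F$ such that $F$ and $F'$ grow at most exponentially.

\medskip

\noindent$\bullet$ {\it The polymer measure:} for a fixed $\beta>0$,
$$
\mu_n(d\w)=\frac1{Z_n}e^{\beta H_n(\w)}P(d\w),\qquad
H_n(\w)=\sum_{t=1}^n\eta(t,\w_t),\qquad Z_n=P[e^{\beta H_n}].
$$
Independent samples $\w^1,\w^2,\dots$ from $\mu_n$, in the same environment, are
called \emph{replicas}.

\begin{example}\rm
Assumption (\ref{eq:q}) holds for the walks of \cite[Example 2.1]{Co}, for which
$q(x)\sim b|x|^{-d-\alpha}$. Assumption (\ref{eq:env}) holds for the standard
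Gaussian law, with $h(y)=y$. It also holds for every compactly supported
Lipschitz density, and for the sum of any bounded variable and an independent
Gaussian of any positive variance.
\end{example}

Constants $c,C$ may change from line to line, and may depend on $q$, $\varphi$ and
$\beta$.

\section{Free energy, and fractional moments}\label{sec:free}

We can write $Z_{s+t}=Z_s\sum_x\mu_s(\w_s=x)Z_t^x$, where the $Z^x_t$ have the law
of $Z_t$ and are independent of the first $s$ time slices. By concavity,
\begin{equation}\label{eq:super}
Q\ln Z_{s+t}\geq Q\ln Z_s+Q\ln Z_t,\qquad
QZ_{s+t}^m\geq QZ_s^m\;QZ_t^m\quad(0<m\leq1).
\end{equation}
Hence the free energy $p=\lim_n\frac1nQ\ln Z_n=\sup_n\frac1nQ\ln Z_n$ exists, and
$0\leq p\leq\lambda(\beta)$. The inequalities (\ref{eq:super}) also hold for
$Z_{n,R}$, the partition function restricted to paths with jumps of length at
most $R$.

The logarithm of $Z_n$, or of any restriction of it to a fixed set of paths, has
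variance at most $Cn$. Indeed, the ratio of the partition function to its value
with the slice $t$ set to zero is $\sum_x\rho(x)e^{\beta\eta(t,x)}$, for a
probability $\rho$ independent of that slice. This ratio and its inverse have
bounded means, and the Efron--Stein inequality applies. In particular
$\frac1n\ln Z_n\to p$ in probability.

As in \cite[Corollary 6.3]{Co}, the {\bf localized phase} is the one where
$p<\lambda(\beta)$.

\begin{definition}\rm
We let $m_c$ be the largest $m\in[0,1]$ such that
\begin{equation}\label{eq:mc}
QZ_n^m\leq e^{mpn}\qquad\mbox{for all }n.
\end{equation}
\end{definition}
By Jensen's inequality and continuity, (\ref{eq:mc}) holds exactly for
$m\in[0,m_c]$. Clearly $m_c=1$ if and only if $p=\lambda(\beta)$.

For large $\ell$, let $Y_\ell$ be the partition function of the loops of length
$\ell$,
$$
Y_\ell=P\Big[e^{\beta H_\ell};\ \w_\ell=0,\ \max_{t\leq\ell}|\w_t|\leq\ell^2\Big],
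$$
and let $Y_\ell(t,x)$ be its translate starting from $(t,x)$. Given $\ell$ and a
level $S$, we call the site $(t,x)$ \emph{rich} if $Y_\ell(t,x)>e^S$, and we write
$$
\pi=\pi(\ell,S)=Q(Y_\ell>e^S).
$$

\begin{lemma}\label{lem:loops}
{\rm(a)} $Q(p\ell-\ln Y_\ell)_+=o(\ell)$.

\noindent{\rm(b)} Let $m_c<m\leq1$. There is $\delta>0$ such that, for infinitely
many $\ell$, some level $S$ satisfies
\begin{equation}\label{eq:rich}
\pi^{1/m}e^S\geq e^{(p+\delta)\ell}\qquad\mbox{and}\qquad\pi\geq e^{-C\ell}.
\end{equation}
\end{lemma}

\pf Fix a large $R$ and let $y=(\ell^2,0,\dots,0)$. A path of length $\ell-2$ with
jumps at most $R$ can be closed into a loop by a jump to $y$ and a jump to $0$. By
(\ref{eq:q}), for large $\ell$,
\begin{equation}\label{eq:close}
Y_\ell\geq\ell^{-C}\,Z_{\ell-2,R}\;e^{\beta\eta(\ell-1,y)+\beta\eta(\ell,0)}.
\end{equation}
So $\liminf\frac1\ell Q\ln Y_\ell\geq\frac1LQ\ln Z_{L,R}$ for all $L$. Letting $R$ and
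then $L$ tend to infinity, the right-hand side tends to $p$. With the variance
bound, this proves (a).

For (b), choose $L$, $R$ and $\delta>0$ with $QZ_{L,R}^m\geq e^{m(p+3\delta)L}$. By
(\ref{eq:super}) and (\ref{eq:close}), $QY_\ell^m\geq e^{m(p+2\delta)\ell}$ for large
$\ell\in2+L\mathbb N$. Since $QY_\ell^2\leq e^{\lambda(2\beta)\ell}$, the values of
$Y_\ell$ above $e^{\lambda(2\beta)\ell}$ contribute at most $1$ to $QY^m_\ell$. Hence
$$
QY_\ell^m\leq2+\sum_{0\leq S\leq\lambda(2\beta)\ell}e^{m(S+1)}\pi(\ell,S),
$$
where $S$ runs over integers. The largest term of the sum gives (\ref{eq:rich}).
\qed

\begin{proposition}\label{prop:theta}
We have $m_c\geq\theta$.
\end{proposition}

\pf Otherwise, take $\ell$ and $S$ from Lemma \ref{lem:loops}(b) with $m=\theta$.
There are at least $1/\pi$ nonzero points $x\in3\ell^2\Z^d$ with
$|x|\leq3\ell^2\lceil\pi^{-1/d}\rceil$. Since $\pi\geq e^{-C\ell}$, they all satisfy
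$q(x)\geq\pi^{1/\theta}e^{-o(\ell)}$. For these points, the events
$\{\eta(1,x)\geq0,\ (1,x)\mbox{ is rich}\}$ are independent and have probability
$c\pi$. With probability at least $1-e^{-c}$ one of them occurs, and then
$$
Z_{\ell+1}\geq\pi^{1/\theta}e^{S-o(\ell)}\geq e^{(p+\delta)\ell-o(\ell)}.
$$
This contradicts the convergence of $\frac1n\ln Z_n$ to $p$. \qed

\section{The replicas seen from a typical time}\label{sec:local}

Small perturbations of the environment will serve as a tool in Section
\ref{sec:slab}, so we allow them from the start. For a real function $u$ and an
integer $r\geq0$, put
$$
u^{[r]}(t,x)=\sum_{|v|\leq r}u(\eta(t,x+v)).
$$
A \emph{perturbed environment} is a field $\zeta=\eta+\e u^{[r]}$, with $\e\geq0$ and
$u\in C^1_c(\R)$, whose \emph{size}
$$
\e(2r+1)^d(\|u\|_\infty+\|u'\|_\infty)
$$
is at most $1$. Its time slices are i.i.d.\ and stationary in space, so its free
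energy exists. The size bounds $|\zeta-\eta|$. In this section $H_n$, $Z_n$ and
$\mu_n$ are computed with $\zeta$ in place of $\eta$. We add a superscript $\zeta$
when two environments are compared.

Let $\|g\|_*=Q[|g(\eta)|e^{4\beta|\eta|}]$. By (\ref{eq:env}), $\|h\|_*<\infty$, and $h$
can be approximated in this norm by functions of $C_c^1(\R)$. If $\Phi$ is a
positive function of the environment and $z$ is a site, then
\begin{equation}\label{eq:fe}
\Big|\frac{\partial\ln\Phi}{\partial\eta(z)}\Big|\leq4\beta
\quad\Longrightarrow\quad
Q\big[\Phi\,|g(\eta(z))|\big]\leq C\|g\|_*\,Q[\Phi].
\end{equation}
This follows by comparing $\Phi$, on both sides, with its value at $\eta(z)=0$.

\begin{lemma}\label{lem:est}
The following hold uniformly in $\zeta$, in $1\leq t\leq n$ and in $v\in\Z^d$.

\noindent{\rm(a)} $Q\mu_n\big[|g(\eta(t,\w_t+v))|\big]\leq C\|g\|_*$ for all measurable
$g$.

\noindent{\rm(b)} $Q\mu_n\big[\sum_{s=1}^n\ln(1+|\w_s-\w_{s-1}|)\big]\leq Cn$.

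\noindent{\rm(c)} Let $F$ be a function of $k$ paths and of $\eta$ outside the slice
$t$, with $|F|\leq1$. Then, up to an error at most $2\beta k\e\|u'\|_\infty$,
$$
Q\mu_n^{\otimes k}\big[F\,h(\eta(t,\w^1_t+v))\big]=
\beta\,Q\mu_n^{\otimes(k+1)}\Big[F\Big(\sum_{i=1}^k\one_{\w^i_t-\w^1_t=v}
-k\one_{\w^{k+1}_t-\w^1_t=v}\Big)\Big].
$$
\end{lemma}

\pf The derivative of $H_n(\w)$ in $\eta(t,x)$ differs from $\one_{\w_t=x}$ by at
most $\e\|u'\|_\infty\leq1$. For (a), apply (\ref{eq:fe}) to $\Phi=\mu_n(\w_t=x)$ and
$z=(t,x+v)$, and sum over $x$.

For (b), let $G$ be $\alpha/2$ times the sum in question. We have
$\mu_n[G]\leq\ln P[e^{\beta H_n+G}]-\ln Z_n$. By Jensen's inequality and
$P[(1+|\w_1|)^{\alpha/2}]<\infty$, the right-hand side has mean at most $Cn$.

For (c), fix the $k$ paths and apply (\ref{eq:ibp}), in the variable
$\eta(t,\w^1_t+v)$, to the function $F\,Z_n^{-k}\exp(\beta\sum_{i\leq k}H_n(\w^i))$.
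The derivative of $Z_n^{-k}$ produces the additional replica. \qed

A \emph{scheme} consists of perturbed environments $\zeta_j$ whose sizes tend to
$0$, and of lengths $n=n_j$. The lengths are either deterministic and tend to
infinity, or uniform on $\{N_j,\dots,2N_j-1\}$ with $N_j\to\infty$. In the second
case the scheme is \emph{averaged}. It is \emph{unperturbed} if $\zeta_j=\eta$ for
all $j$.

Let $\PP_j$ be the law of the following experiment. Draw $n$, then a uniform time
$t\in\{1,\dots,n\}$, then an independent environment, and then replicas from
$\mu_n^{\zeta_j}$. For $i,i'\geq1$, $s\in\Z$ and $v\in\Z^d$, record
$$
\Delta^{ii'}_s=\w^i_{t+s}-\w^{i'}_{t+s},\qquad
\sigma^i_s=\w^i_{t+s}-\w^i_{t+s-1},\qquad
h^i_s(v)=h\big(\eta(t+s,\w^i_{t+s}+v)\big),
$$
with the value $0$ if $t+s\notin[1,n]$. We let $\Delta^{ii'}_s$ take values in the
one-point compactification $\Z^d\cup\{\infty\}$. By Lemma \ref{lem:est}(a,b), the
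$\sigma^i_s$ are tight in $\Z^d$ and the $h^i_s(v)$ are uniformly integrable. So the
array converges in law along a subsequence. We call the limit $\PP$ a
{\bf local limit} of the scheme. Limits in $j$ are taken along this subsequence.

Under $\PP$ the array is exchangeable in the replicas and stationary in $s$. Write
$$
i\sim i'\qquad\mbox{if}\qquad\Delta^{ii'}_0\neq\infty.
$$
This is a.s.\ an equivalence relation. Since the jumps are finite, $i\sim i'$ holds
if and only if $\Delta^{ii'}_s\neq\infty$ for all $s$. The relation is therefore
invariant under time shifts. Its classes are the {\bf corridors}, and $\Pi_k$ now
denotes the partition that they induce on $\{1,\dots,k\}$.

By the ergodic theorem, the limits
$$
e^i(v)=\lim_{L\to\infty}\frac1L\sum_{s=1}^Lh^i_s(v)
$$
exist a.s.\ and in $L^1$, and they are shift invariant. Let
$\cT_k=\sigma(e^i(v):i\leq k,\ v\in\Z^d)$.

\begin{theorem}\label{th:seat} {\bf Seating rule.}
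In any local limit, the series $\kappa_i=\beta^{-1}\sum_ve^i(v)$ converges
absolutely, and $\kappa_1=\PP(1\not\sim2\mid\cT_1)\in[0,1]$. If $i\leq k$ and $B$ is
the block of $i$ in $\Pi_k$, then
\begin{equation}\label{eq:GG}
\PP(k+1\sim i\mid\Pi_k,\cT_k)=\frac{|B|-\kappa_i}k.
\end{equation}
\end{theorem}

\pf Apply Lemma \ref{lem:est}(c) to a product $F=F_1F_2$. Here $F_1$ is a function
of the indicators of $\{|\Delta^{ii'}_0|\leq r\}$, $i,i'\leq k$, and $F_2$ is a
bounded continuous function of finitely many averages
$\frac1L\sum_{s=1}^Lh^i_s(v')$, $i\leq k$. For fixed paths, these averages do not
involve the slice $t$. Let $j\to\infty$, and then $L,r\to\infty$. By a monotone class
argument, we obtain
\begin{equation}\label{eq:GGv}
\EE[F\,h^1_0(v)]=\beta\,\EE\Big[F\Big(\sum_{i=1}^k\one_{\Delta^{i1}_0=v}
-k\one_{\Delta^{k+1,1}_0=v}\Big)\Big]
\end{equation}
for all bounded $F$ measurable with respect to $\Pi_k$ and $\cT_k$. Such an $F$ is
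shift invariant, so the left-hand side equals $\EE[F\,e^1(v)]$.

For $k=1$ this reads $e^1(v)=\beta(\one_{v=0}-\PP(\Delta_0^{21}=v\mid\cT_1))$, which
proves the first claims. Summing (\ref{eq:GGv}) over $v$ gives (\ref{eq:GG}) for
$i=1$. The other cases follow by exchangeability. \qed

To recover (\ref{eq:seat}), it remains to show that the $\kappa_i$ are constant and
to find their value.

\section{Existence of many corridors}\label{sec:many}

\begin{proposition}\label{prop:lower}
In any local limit of an unperturbed scheme, $\kappa_1\geq m_c$ a.s.
\end{proposition}

With Proposition \ref{prop:theta}, this already shows that two replicas are in
different corridors with probability at least $\theta$.

\medskip

\pf Write $m=m_c>0$. Fix $r$ and $\delta>0$. Choose $u\in C^1_c(\R)$ with
$C(2r+1)^d\|u-h\|_*\leq\delta$, where $C$ is the constant of (\ref{eq:fe}).

We first consider a single slice $t$. Let $\rho$ be a fixed probability on $\Z^d$,
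and set
$$
X_\e=\sum_x\rho(x)e^{\beta\eta(t,x)-\beta\e u^{[r]}(t,x)},\qquad
\tilde\rho(x)=\frac{\rho(x)e^{\beta\eta(t,x)}}{X_0}.
$$
By (\ref{eq:ibp}),
$$
Q\Big[X_0^m\sum_x\tilde\rho(x)h^{[r]}(t,x)\Big]
=\beta\,Q\Big[X_0^m\Big(1-(1-m)\sum_{|x-y|\leq r}\tilde\rho(x)\tilde\rho(y)\Big)\Big]
\geq m\beta\,QX_0^m.
$$
By (\ref{eq:fe}) with $\Phi=X_0^m\tilde\rho(x)$, replacing $h$ by $u$ changes the
left-hand side by at most $\delta\,QX_0^m$. Since $u$ is bounded,
$$
X_\e^m\leq X_0^m\Big(1-m\beta\e\sum_x\tilde\rho(x)u^{[r]}(t,x)+C_{u,r}\,\e^2\Big)
\qquad(0<\e\leq1).
$$
Put $b=m\beta-2\delta$. We can thus fix $\e>0$, independent of $\rho$, such that
\begin{equation}\label{eq:slice}
QX_\e^m\leq e^{-m\beta\e b}\,QX_0^m.
\end{equation}

For a set $A$ of times, let $Z_n^A$ be the partition function in which $\eta$ is
replaced by $\eta+\e(b-u^{[r]})$ on the slices of $A$. Apply (\ref{eq:slice}) to
these slices one at a time, conditionally on all the other slices. This gives
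$$
Q(Z^A_n)^m\leq QZ_n^m\leq e^{mpn}.
$$
Now take a family of disjoint intervals $I\subset[1,n]$ of $L$ integers each, and
let $A$ range over all unions of these intervals. By subadditivity of
$y\mapsto y^m$,
$$
Q\ln\sum_AZ_n^A\leq\frac1m\ln\sum_AQ(Z_n^A)^m\leq pn+\frac{n\ln2}{mL}.
$$
On the other hand, with $G_I=\sum_{s\in I}(b-u^{[r]}(s,\w_s))$,
$$
\sum_AZ^A_n=Z_n\,\mu_n\Big[\prod_I(1+e^{\beta\e G_I})\Big]
\geq Z_n\exp\Big(\beta\e\,\mu_n\Big[\sum_I(G_I)_+\Big]\Big).
$$
Hence $Q\mu_n[\sum_I(G_I)_+]\leq n\ln2/(m\beta\e L)+o(n)$. The intervals of length $L$
can be split into $L$ such families. We sum over the families, divide by $nL$, and
return from $u$ to $h$ with Lemma \ref{lem:est}(a).In the local limit this gives
$$
\EE\Big(b-\frac1L\sum_{s=1}^L\sum_{|v|\leq r}h^1_s(v)\Big)_+
\leq\frac{\ln2}{m\beta\e L}+\delta .
$$
Letting $L\to\infty$ and then $\delta\to0$, we get
$\sum_{|v|\leq r}e^1(v)\geq m\beta$ a.s. Finally let $r\to\infty$. \qed

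\section{Insertion of a slab}\label{sec:slab}

We now lengthen the polymer by inserting fresh environment at the time $t$. Each
corridor then has an independent chance of meeting a rich site. Given a scheme,
$\ell$ and $S$, define the frequency of rich sites along the polymer by
$$
f_j(\ell,S)=\mbox{the average over $n$ and $t$ of }\
Q\mu^{\zeta_j}_{n+\ell}\big((t,\w_t)\mbox{ is rich}\big).
$$
Rich sites are always defined in terms of $\eta$.

\begin{proposition}\label{prop:insert}
Consider a local limit of an averaged scheme, and $m\in(0,1]$ such that
$\PP(\kappa_1\geq m)>0$. Then
$$
\liminf_{j\to\infty}f_j(\ell,S)\geq\pi(\ell,S)^{1/m}\,e^{S-p\ell-o(\ell)},
$$
where $o(\ell)$ does not depend on $S$.
\end{proposition}

\pf The constants $c_1,c_2>0$ below depend on the local limit and on $m$, but not
on $k$, $\ell$ or $S$.

\smallskip

\noindent{\it Step 1: counting corridors.} Let $O_i$ be the event that $\{i\}$ is a
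block of $\Pi_k$. By (\ref{eq:GG}) and successive conditioning,
\begin{align*}
\PP(O_1\mid\cT_1)&=\prod_{l=1}^{k-1}\Big(1-\frac{1-\kappa_1}l\Big)
\leq k^{\kappa_1-1},\\
\PP(O_1\cap O_2\mid\cT_2)&\leq\prod_{l=2}^{k-1}
\Big(1-\frac{2-\kappa_1-\kappa_2}l\Big)\leq4k^{\kappa_1+\kappa_2-2}.
\end{align*}
The first product equals $\Gamma(k-1+\kappa_1)/(\Gamma(\kappa_1)\Gamma(k))$, which is
at least $c(m)k^{\kappa_1-1}$ when $\kappa_1\geq m$. So the variable
$$
X=\sum_{i\leq k}k^{-\kappa_i}\one_{O_i}\one_{\kappa_i\geq m}
$$
satisfies $\EE X\geq c(m)\PP(\kappa_1\geq m)$ and $\EE X^2\leq5$. The partition
$\Pi_k$ has at least $k^mX$ blocks. By the Paley--Zygmund inequality, for all $k$,
\begin{equation}\label{eq:blocks}
\PP(\Pi_k\mbox{ has at least }c_1k^m\mbox{ blocks})\geq c_1.
\end{equation}

\noindent{\it Step 2: the gain from an insertion.} Under $\PP_j$, insert $\ell$ new
independent slices between the slices $t$ and $t+1$. Let $Z$ and $Z'$ be the
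partition functions, of lengths $n$ and $n+\ell$, before and after the insertion.
Given $n$ and $t$, the new environment has the same law as the old one.

Let $\rho$ be the law of $\w_t$ under the old polymer measure. Let $Y(x)$ be the
value of $Y_\ell(t,x)$ in the new environment. It only involves the inserted
slices, so it is independent of $\rho$. An old path with $\w_t=x$ and a loop at $x$
together form a new path. Hence, for large $j$,
\begin{equation}\label{eq:glue}
\mbox{the paths with $\w_t=x$ contribute at least $\frac12Z\rho(x)Y(x)$ to $Z'$}.
\end{equation}
The factor $\frac12$ absorbs the perturbation in the inserted slices. By Jensen's
inequality, $\ln(Z'/Z)\geq\sum_x\rho(x)\ln Y(x)-\ln2$. Lemma \ref{lem:loops}(a) then
gives
$$
\limsup_j\EE_j\big(p\ell-\ln(Z'/Z)\big)_+=o(\ell).
$$
Write $a_n=Q\ln Z_n^{\zeta_j}$. Then $a_n/n\to p$ as $j\to\infty$, uniformly in
$n\geq N_j$. Since the scheme is averaged,
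$$
\EE_j\ln(Z'/Z)=\frac1{N_j}\sum_{i=0}^{\ell-1}(a_{2N_j+i}-a_{N_j+i})
\longrightarrow p\ell .
$$
The last two displays imply that
\begin{equation}\label{eq:gain}
\limsup_j\EE_j\big(\ln(Z'/Z)-p\ell\big)_+=o(\ell).
\end{equation}

\noindent{\it Step 3: the mass of the rich sites.} We may assume $\pi>0$. Let
$$
k=\lceil\pi^{-1/m}\rceil,\qquad U=\rho\{x:Y(x)>e^S\}.
$$
By (\ref{eq:blocks}), with $\PP_j$-probability at least $c_1-o(1)$, the positions
$\w^1_t,\dots,\w^k_t$ of the old replicas include at least $c_1/\pi$ points at
mutual distances larger than $2\ell^2$. The variables $Y(x)$ at these points are
independent. So, with $3c_2=c_1(1-e^{-c_1})$,
$$
3c_2-o(1)\leq\PP_j\big(Y(\w^i_t)>e^S\mbox{ for some }i\leq k\big)
\leq\EE_j\min(1,kU).
$$
It follows that $\PP_j(U\geq c_2/k)\geq2c_2-o(1)$. By (\ref{eq:gain}) and Markov's
inequality, with probability at least $c_2$ for large $j$ we have both
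$$
U\geq c_2/k\qquad\mbox{and}\qquad Z'/Z\leq e^{p\ell+o(\ell)}.
$$
By (\ref{eq:glue}), $f_j(\ell,S)\geq\frac12e^S\,\EE_j[UZ/Z']$. Since
$k\leq2\pi^{-1/m}$, the result follows. \qed

\begin{theorem}\label{th:kappa}
In any local limit of an unperturbed scheme, $\kappa_1=m_c$ a.s.
\end{theorem}

\pf We first claim that $\kappa_1\leq m_c$ a.s.\ for every averaged scheme,
perturbed or not. Otherwise $\PP(\kappa_1\geq m)>0$ for some $m\in(m_c,1]$. Take
$\ell$ and $S$ from Lemma \ref{lem:loops}(b). Proposition \ref{prop:insert} gives
$\liminf_jf_j\geq e^{\delta\ell-o(\ell)}$, which is impossible for large $\ell$ since
$f_j\leq1$.

We now remove the averaging over the length. Put
$$
D^\zeta_n(r)=\frac1n\sum_{t=1}^nQ(\mu_n^\zeta)^{\otimes2}(|\w^1_t-\w^2_t|>r).
$$
Consider a local limit of an unperturbed scheme, and let
$\bar\kappa=\EE\kappa_1=\PP(1\not\sim2)$. Then
$\limsup_nD_n^\eta(r)\geq\bar\kappa$ for all $r$.

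For each $j$, choose $u_j\in C_c^1(\R)$ with $(2j+1)^d\|u_j-h\|_*\leq1/j$. Then
choose $\e_j>0$ such that $\zeta_j=\eta+\e_ju_j^{[j]}$ has size at most $1/j$. By
Lemma \ref{lem:est}(a), and (c) with $k=1$ and $F=1$,
$$
\frac1nQ\mu_n^\zeta\Big[\sum_{t=1}^nu_j^{[j]}(t,\w_t)\Big]=\beta D_n^\zeta(j)+O(1/j),
\qquad\zeta\in\{\eta,\zeta_j\},
$$
uniformly in $n$. The logarithm of the partition function is convex in $\e$, so
$$
\beta D^\eta_n(j)-\frac Cj\ \leq\
\frac{Q\ln Z_n^{\zeta_j}-Q\ln Z_n^\eta}{\beta\e_jn}
\ \leq\ \beta D_n^{\zeta_j}(j)+\frac Cj .
$$
The middle term converges as $n\to\infty$. Therefore we can find $N_j\geq j$ such
that $D_n^{\zeta_j}(j)\geq\bar\kappa-C/j$ for \emph{all} $n\geq N_j$. Let $\PP'$ be a
local limit of the averaged scheme defined by $\zeta_j$ and $N_j$. It satisfies
$\PP'(|\Delta^{12}_0|>r)\geq\bar\kappa$ for every $r$. By the first claim,
$$
\bar\kappa\leq\PP'(1\not\sim2)=\EE'\kappa_1\leq m_c.
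$$
Since $\kappa_1\geq m_c$ a.s.\ under $\PP$ by Proposition \ref{prop:lower}, the
theorem is proved. \qed

\section{The value of the exponent}\label{sec:value}

\begin{theorem}\label{th:mc}
In the localized phase, $m_c=\theta$.
\end{theorem}

The proof uses the polynomial volume growth of $\Z^d$. Throughout this section
the environment is unperturbed, we write $m=m_c$, and \emph{we assume that
$m>\theta$}. We will show that the polymer then visits rich sites too rarely for
Proposition \ref{prop:insert} to hold, unless $m=1$.

Let $Z_t(x)=P[e^{\beta H_t};\w_t=x]$ and $A(t)=\sum_xQZ_t(x)^m$, with $A(0)=1$.

\begin{lemma}\label{lem:A}
There is $b<\infty$ such that $A(t)\leq C(1+t)^be^{mpt}$ for all $t$.
\end{lemma}

\pf By subadditivity, $A(t)\leq(e^{\lambda(m\beta)}\sum_xq(x)^m)^t<\infty$. Fix
$T\geq1$ and let $M=\max_{t\leq T}A(t)e^{-mpt}$. Choose $\alpha'<\alpha$ with
$\gamma_0=m(d+\alpha')-d>0$, and let $R_0\geq1$. We split the paths of length
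$t\leq T$ according to their longest jump.

The paths with no jump longer than $R_0$ end within distance $TR_0$ of the origin.
By (\ref{eq:mc}), they contribute at most $(3TR_0)^de^{mpt}$ to $A(t)$.

For any other path, the longest jump has length in $(R/2,R]$ with $R=2^iR_0$ for
some $i\geq1$. It is first made at some step $s+1$, and it lands at a point $y$
with $|y|\leq TR$. For given $R$, $s$ and $y$, these paths contribute to $Z_t(x)$ at
most
$$
Z_s\times CR^{-d-\alpha'}\times e^{\beta\eta(s+1,y)}\times\tilde Z .
$$
Here $\tilde Z$ is the partition function from $(s+1,y)$ to $(t,x)$, and the random
factors are independent. We take the $m$-th moment, apply (\ref{eq:mc}) to $Z_s$,
and sum over $x,y,s$ and $R$. This yields
$$
M\leq(3TR_0)^d+CT^{d+1}R_0^{-\gamma_0}M.
$$
It suffices to choose $R_0^{\gamma_0}=2CT^{d+1}$. \qed

\begin{lemma}\label{lem:jumps}
Let $J_{n,R}=\sum_{t=1}^n\ln_+(|\w_t-\w_{t-1}|/R)$. There is $\gamma_1>0$ such that
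$$
\limsup_{n\to\infty}\frac1nQ\mu_n[J_{n,R}]\leq CR^{-\gamma_1}\qquad\mbox{for all }R\geq1.
$$
\end{lemma}

\pf By Lemma \ref{lem:est}(b) we may assume that $R$ is large. Choose $a>0$ with
$\sum_x(q(x)|x|^a)^m<\infty$, and let $\hat Z_n=P[e^{\beta H_n+aJ_{n,R}}]$. This is a
partition function whose jump weights are at most $q+q'$, where
$q'(x)=q(x)(|x|/R)^a$. Note that
$$
\delta_R:=e^{\lambda(m\beta)}\sum_xq'(x)^m\leq CR^{-am}.
$$
Expand according to the steps that use $q'$, and to the positions just before and
after these steps. By subadditivity and independence,
$$
Q\hat Z_n^m\leq\sum_{k\geq0}\delta_R^k\sum_{t_0+\dots+t_k=n-k}A(t_0)\cdots A(t_k).
$$
By Lemma \ref{lem:A}, $\sum_tA(t)e^{-(mp+s)t}\leq Cs^{-b-1}$ for $0<s\leq1$. We take
$s=C'R^{-am/(b+1)}$ with $C'$ so large that $C\delta_Rs^{-b-1}\leq\frac12$. Then
$\sum_ne^{-(mp+s)n}Q\hat Z_n^m<\infty$. By Jensen's inequality,
$$
a\,Q\mu_n[J_{n,R}]\leq\frac1m\ln Q\hat Z_n^m-Q\ln Z_n\leq\frac{sn}m+o(n),
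$$
which is the claim with $\gamma_1=am/(b+1)$. \qed

\begin{lemma}\label{lem:visits}
There is $\gamma>0$ such that, for all $\ell$ and $S$ with $\pi>0$,
$$
\limsup_{n\to\infty}\frac1n\sum_{t=1}^nQ\mu_n\big((t,\w_t)\mbox{ is rich}\big)
\leq C\ell\,\pi^\gamma .
$$
\end{lemma}

\pf Fix a residue class modulo $\ell$, and count only the rich sites whose time is
in this class. Sites at distinct times of the class are rich independently. Let
$\nu(\tau,x)=c(\tau+|x|)^{-d-2}$ be a probability on $\{1,2,\dots\}\times\Z^d$. With
$z_0=(0,0)$, put
$$
\Xi=\sum_{k=0}^n\ \sum_{z_1,\dots,z_k}\ \prod_{i=1}^k
\frac{\nu(z_i-z_{i-1})}\pi\,\one_{\{z_i\mbox{\scriptsize\ is rich}\}},
$$
where the times of the $z_i$ are in the class and strictly increasing. Then
$Q\,\Xi\leq n+1$, so $Q\ln\Xi\leq\ln(n+1)$.

Suppose that a path $\w$ visits $k=k(\w)$ such sites up to time $n$, with
successive increments $(\tau_i,x_i)$. Keeping the corresponding term in $\Xi$, we
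get for all $R\geq1$
$$
k\ln\frac1\pi\leq\ln\Xi+C\sum_{i=1}^k\ln\big(2(\tau_i+|x_i|)\big)
\leq\ln\Xi+Ck\ln\frac{4Rn}k+CJ_{n,R}.
$$
The second inequality uses $\sum_i\tau_i\leq n$, and the fact that $|x_i|$ is at
most $\tau_i$ times the longest jump between $z_{i-1}$ and $z_i$.

Let $f=\limsup_n\frac1nQ\mu_n[k(\w)]\leq1$, and assume $f>0$. By concavity and Lemma
\ref{lem:jumps},
$$
f\ln\frac1\pi\leq Cf\ln\frac{4R}f+CR^{-\gamma_1}.
$$
The choice $R=f^{-1/\gamma_1}$ gives $\ln(1/\pi)\leq C(1+\ln(1/f))$, with $C$
independent of $\ell$ and $S$. Hence $f\leq e\,\pi^{1/C}$. It remains to sum over the
$\ell$ classes. \qed

\pf {\it Proof of Theorem \ref{th:mc}.} In the localized phase $m_c<1$, and
$m_c\geq\theta$ by Proposition \ref{prop:theta}. Suppose that $m_c>\theta$, and let
$\gamma$ be as in Lemma \ref{lem:visits}. Choose $m'\in(m_c,1]$ with
$1/m_c-1/m'\leq\gamma$, and take $\ell$ and $S$ from Lemma \ref{lem:loops}(b) applied
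to $m'$.

Consider a local limit of an unperturbed averaged scheme. By Proposition
\ref{prop:lower}, Proposition \ref{prop:insert} applies with $m=m_c$. Together with
Lemma \ref{lem:visits}, it gives
$$
C\ell\,\pi^\gamma\ \geq\ \pi^{1/m_c}e^{S-p\ell-o(\ell)}
\ \geq\ \pi^\gamma\,\pi^{1/m'}e^{S-p\ell-o(\ell)}
\ \geq\ \pi^\gamma e^{\delta\ell-o(\ell)}.
$$
This is false for large $\ell$. \qed

\section{Phase diagram, corridors and localization}\label{sec:phase}

The localized phase is an interval $(\beta_c,\infty)$, with $\beta_c\in[0,\infty]$
\cite{CY,Co}. The entropy criterion of \cite[Proposition 5.1]{Co} gives
$\beta_c<\infty$ when $\eta$ is unbounded above. By \cite{JL}, $\beta_c=0$ if and
only if the difference of two independent walks is recurrent. These facts locate
the phase, and are not used in our proofs.

For a partition $\Pi$ of $\{1,\dots,k\}$, let $\mathcal C(\Pi,r,t,L)$ be the following
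event for $k$ replicas: at all times $s\in[t,t+L]$, we have
$|\w^i_s-\w^{i'}_s|\leq r$ if and only if $i$ and $i'$ are in the same block of
$\Pi$. Let also
$$
M_l(n,t,r)=\max_{x_1,\dots,x_l\in\Z^d}\mu_n\Big(\min_{i\leq l}|\w_t-x_i|\leq r\Big)
$$
be the largest mass that $l$ cubes of radius $r$ can capture at time $t$.

\begin{theorem}\label{th:main} {\bf Law of the corridors.}
Let $d\geq1$ and $\alpha>0$, assume (\ref{eq:q}) and (\ref{eq:env}), and let
$\theta=d/(d+\alpha)$. In the localized phase, the following hold.

\smallskip

\noindent{\rm(a)} For all $k\geq1$, $L\geq0$ and all partitions $\Pi$ of
$\{1,\dots,k\}$, with ${\sf P}_\theta$ as in (\ref{eq:eppf}),
$$
\lim_{r\to\infty}\limsup_{n\to\infty}\Big|\frac1n\sum_{t=1}^{n-L}
Q\mu_n^{\otimes k}\big(\mathcal C(\Pi,r,t,L)\big)-{\sf P}_\theta(\Pi)\Big|=0.
$$
{\rm(b)} Let $(w_i)$ have law ${\rm PD}(\theta)$. For all $l\geq1$ and all continuous
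$F:[0,1]^l\to\R$,
$$
\lim_{r\to\infty}\limsup_{n\to\infty}\Big|\frac1n\sum_{t=1}^n
Q\,F\big((M_i(n,t,r))_{i\leq l}\big)
-{\sf E}\,F\big((w_1+\dots+w_i)_{i\leq l}\big)\Big|=0.
$$
{\rm(c)} The limit of $\frac1n\ln QZ_n^m$ equals $mp$ for $0<m\leq\theta$, and is
strictly larger than $mp$ for $\theta<m\leq1$.

\smallskip

\noindent If instead $p=\lambda(\beta)$, then $\frac1n\sum_tQM_l(n,t,r)\to0$ for all $l$
and $r$.
\end{theorem}

\pf By Theorems \ref{th:seat} and \ref{th:kappa}, in every local limit of an
unperturbed scheme the corridors follow the seating rule (\ref{eq:seat}) with
parameter $m_c$. In particular $\PP(1\sim2)=1-m_c$. Every sequence of lengths has a
local limit, so for all $r$
\begin{equation}\label{eq:pair}
\limsup_{n\to\infty}\frac1n\sum_{t=1}^nQ\mu_n^{\otimes2}(|\w^1_t-\w^2_t|\leq r)
\leq1-m_c.
\end{equation}
If $p=\lambda(\beta)$, then $m_c=1$. The last claim follows, because
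$M_l\leq lM_1$ and $M_1(n,t,r)^2\leq\mu_n^{\otimes2}(|\w^1_t-\w^2_t|\leq2r)$.

In the localized phase, $m_c=\theta$ by Theorem \ref{th:mc}. Then (c) follows from
(\ref{eq:super}) and Jensen's inequality.

Suppose that (a) or (b) fails. There are then $r_j\to\infty$ and $n_j\to\infty$ along
which the difference stays away from $0$. By (\ref{eq:pair}), we can take $n_j$ so
large that $\PP_j(|\Delta^{12}_0|\leq2r_j)\leq1-\theta+1/j$. Pass to a local limit.
Since $\PP(|\Delta_0^{12}|\leq r)\to1-\theta$ as $r\to\infty$, we have for every
fixed $s$
\begin{equation}\label{eq:gap}
\lim_{r\to\infty}\limsup_{j\to\infty}\PP_j(r<|\Delta^{12}_s|\leq2r_j)=0.
\end{equation}
So, up to an error which vanishes as $r\to\infty$, we may replace $r_j$ by a fixed
$r$ in the event $\mathcal C$. The relation $\sim$ is shift invariant, so the
probability of this event tends to $\PP(\Pi_k=\Pi)={\sf P}_\theta(\Pi)$ as
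$j\to\infty$ and then $r\to\infty$. Hence (a) cannot fail.

For (b), let $\hat M_i$ be defined like $M_i(n_j,t,r_j)$, with the empirical measure
of $\w^1_t,\dots,\w^k_t$ in place of the law of $\w_t$. The unions of $l$ cubes form
a Vapnik--Chervonenkis class. The uniform law of large numbers for such classes
\cite{VW} gives $\EE_j|M_i-\hat M_i|\leq C(l,d)k^{-1/2}$ for $i\leq l$, uniformly in
$j$. By (\ref{eq:gap}), the $k\hat M_i$, $i\leq l$, converge jointly in law to the
sums of the $i$ largest block sizes of $\Pi_k$. Letting $k\to\infty$, we see that
(b) cannot fail either. \qed

The case $k=2$, $L=0$ of (a), together with (\ref{eq:pair}), gives an order
parameter which takes only two values.

\begin{corollary}
The mean fraction of time that two replicas spend at bounded distance is
$$
\lim_{r\to\infty}\liminf_{n\to\infty}\frac1n\sum_{t=1}^n
Q\mu_n^{\otimes2}(|\w^1_t-\w^2_t|\leq r)=
\begin{cases}
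0&\mbox{if }p=\lambda(\beta),\\[1mm]
\dfrac\alpha{d+\alpha}&\mbox{if }p<\lambda(\beta),
\end{cases}
$$
and the same holds with $\limsup$.
\end{corollary}

The corridors can also be recognized from the actual meetings of the replicas.

\begin{corollary}
In the localized phase, consider a local limit of an unperturbed scheme. The
overlap $\mathcal R=\lim_L\frac1L\sum_{s=1}^L\one_{\Delta_s^{12}=0}$ vanishes with
probability $\theta$, and is positive with probability $1-\theta$.
\end{corollary}

\pf The limit exists by the ergodic theorem, and it vanishes if $1\not\sim2$. We show
that it is a.s.\ positive if $1\sim2$. Let
$\mathcal R_L=\frac1L\sum_{s=2}^{L+1}\one_{\Delta^{12}_s=0}$. Fix $K$ and $\delta>0$, and
let $G$ be the event that $|\w^2_{t+s}-\w^1_t|\leq K$ for $|s|\leq2$. Choose $y$ such
that $q(x)>0$ whenever $|x|\geq|y|-K$.

On $G$, replace the positions of $\w^2$ at the times $t-1,t,t+1$ by
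$\w^1_t+y,\ \w^1_t,\ \w^1_t+y$. This map has bounded multiplicity and preserves
$\mathcal R_L$. By Lemma \ref{lem:est}(a), outside an event of probability $\delta$
the environment is bounded at the sites involved. The weight of the path is then
reduced by at most a bounded factor. Thus, for $\e>0$,
$$
\PP_j(G,\ \mathcal R_L\leq\e)\leq\delta
+C(K,\delta)\,\PP_j(\Delta^{12}_0=0,\ \mathcal R_L\leq\e)+o(1).
$$
Let $j\to\infty$ and then $L\to\infty$. By stationarity,
$\PP(\Delta^{12}_0=0,\mathcal R\leq\e)=\EE[\mathcal R;\mathcal R\leq\e]\leq\e$. Letting
$\e\to0$, then $\delta\to0$, then $K\to\infty$, we get $\PP(1\sim2,\ \mathcal R=0)=0$.
\qed

\begin{example}\rm {\it Cauchy jumps.}
Let $d=1$ and $q(x)=b/x^2$ for $x\neq0$. The difference of two walks is recurrent,
so Theorem \ref{th:main} applies for every $\beta>0$, with $\theta=1/2$. The masses
of the corridors have the law of the ranked lengths of the intervals into which
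the zeros of a Brownian motion cut $[0,1]$, see \cite{PY}.
\end{example}

\begin{remark}\rm
(i) No finite number of corridors carries the polymer measure. Since $w_l$ is
a.s.\ of order $l^{-1/\theta}$, the mass outside the $l$ best corridors is of order
$l^{-\alpha/d}$.

\noindent(ii) Theorem \ref{th:main} describes windows of any fixed length around a
typical time. It does not say whether the partitions at two times of order $n$
apart coincide, and it does not cover the endpoint $t=n$. We leave both questions
open.

\noindent(iii) The density of the environment is needed only for the integration
by parts (\ref{eq:ibp}). We expect the theorem to hold without it, for instance in
a Bernoulli environment, but we have no proof.
\end{remark}

\end{document}
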